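\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notations}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ua}{u_{app}}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Non-uniqueness for supercritical Schr\"odinger equations]{Non-uniqueness of finite energy solutions for supercritical defocusing Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

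\begin{document}

\begin{abstract}
Starting from an unstable standing wave of infinite mass, we construct unstable self-similar solutions of the defocusing Schr\"odinger equation on $\R^d$. They show that, for every $d\geq3$ and every energy-supercritical power, one finite energy datum can give rise to a continuum of solutions which all conserve mass and energy. They also give non-uniqueness in $H^s$ below the scaling index, in particular in $L^2(\R^3)$ for the cubic equation.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{nls}
\left\{
\begin{aligned}
&i\partial_tu+\Delta u=f(u):=|u|^{p-1}u,\quad (t,x)\in\R^{1+d},\\
&u(0,x)=u_0(x),
\end{aligned}
\right.
\end{equation}
where $d\geq2$ and $p>1+\frac4d$ is a real number. Set
$$\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha>0.$$
The mass $\|u\|_{L^2}^2$ and the energy $\int\big(\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}\big)$ are defined on the space $\E=H^1\cap L^{p+1}$. The equation is energy-supercritical when $s_c>1$, that is, when $d\geq3$ and $p>\frac{d+2}{d-2}$.

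We use the following two definitions.

\begin{defi}
(Regular solution) A regular solution of \eqref{nls} on $[0,T]$ is a function $u\in C([0,T];L^2)$ with $f(u)\in L^1([0,T];L^2)$ which satisfies Duhamel's formula, and which is a bounded classical solution on $[t_0,T]\times\R^d$ for every $t_0\in(0,T)$.
\end{defi}

\begin{defi}\label{defadm}
(Admissible datum) Let $b>0$, $c_1\in\C\setminus\{0\}$ and $\gamma=\alpha+i/b$. A function $u_0\in C^\infty(\R^d\setminus\{0\})$ is $(b,c_1)$-admissible if there are $r_0>0$ and $\beta\in(\frac d2,d-\alpha)$ such that
\begin{itemize}
\item $u_0(x)=c_1|x|^{-\gamma}$ for $0<|x|\leq r_0$;
\item $|\partial^\ell u_0(x)|\leq C_\ell|x|^{-\beta-|\ell|}$ for $|x|\geq r_0$ and all $\ell\in\N^d$;
\item either $p$ is an odd integer, or $|u_0(x)|\geq c|x|^{-\beta}$ for $|x|\geq r_0$.
\end{itemize}
\end{defi}

\begin{nota}
The positive constants $c,C$, and those implied by $\lesssim$, $\gtrsim$, $\sim$, never depend on the time and space variables. They may depend on $b$, unless the contrary is stated. We write $f'$ and $D^qf$ for the real differentials of $f$. The space $\Sigma^k$ has the norm
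$$\|w\|_k^2=\sum_\Gamma\|\Gamma w\|_{L^2}^2,\qquad \Gamma=x^\ell\partial_{i_1}\cdots\partial_{i_j},\quad |\ell|+j\leq k,$$
where the sum runs over ordered lists $(i_1,\dots,i_j)$.
\end{nota}

Our main result is the following.

\begin{theo}\label{thmenergy}
Let $d\geq3$ and $p>\frac{d+2}{d-2}$. There exist $u_0\in\E$ of arbitrarily small norm, $T>0$, and regular solutions
$$u^\eps\in C([0,T];\E),\qquad \eps\in[-1,1],$$
of \eqref{nls} with the same datum $u_0$, which conserve mass and energy, and such that
$$u^\eps(t)\neq u^{\eps'}(t)\quad\text{for all }\eps\neq\eps'\text{ and }0<t\leq T.$$
If $p$ is an odd integer, the data $u_0$ for which such a family exists are dense in $\E$.
\end{theo}

The data in Theorem \ref{thmenergy} are smooth except at one point, where they have the form $c_1|x|^{-\alpha-i/b}$. The non-uniqueness is caused by this singularity, and it occurs in the whole range $s_c>0$.

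\begin{theo}\label{thmgen}
Let $d\geq2$ and $p>1+\frac4d$. There exist $b>0$ and $c_1\neq0$ with the following property. For every $(b,c_1)$-admissible $u_0$ there are $T>0$ and regular solutions $u^\eps$, $\eps\in[-1,1]$, of \eqref{nls} on $[0,T]$ such that:\\
$(i)$ $u^\eps\in C([0,T];H^s)$ for all $s<s_c$, and $u^\eps$ conserves mass;\\
$(ii)$ if $s_c>1$, then $u^\eps\in C([0,T];\E)$ and $u^\eps$ conserves energy;\\
$(iii)$ if $\eps\neq\eps'$ and $0<t\leq T$, then $u^\eps(t)$ and $u^{\eps'}(t)$ are not proportional.
\end{theo}

Let $d_{\mathrm{pr}}(v_1,v_2)=\arccos\frac{|\langle v_1,v_2\rangle|}{\|v_1\|_{L^2}\|v_2\|_{L^2}}$ be the projective distance. We obtain geometric and projective instability, in the sense of \cite{BZ,Th1}, with initial data which converge.

\begin{coro}\label{coro}
Let $d\geq2$ and $p>1+\frac4d$. Let $X=H^s$ with $0\leq s<s_c$, or $X=\E$ if $s_c>1$. There are $T'>0$ and two families $v_h^1,v_h^2\in C([0,T'];X)$ of bounded classical solutions such that $v_h^1(0)$ and $v_h^2(0)$ have the same limit in $X$ as $h\to0$, while for every $t\in(0,T']$
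$$\lim_{h\to0}\|v_h^1(t)-v_h^2(t)\|_{L^2}>0,\qquad \lim_{h\to0}d_{\mathrm{pr}}\big(v_h^1(t),v_h^2(t)\big)>0.$$
\end{coro}

Thus the flow of bounded solutions has no continuous extension to $X$, even with values in distributions.

\medskip
In \cite{GV}, J. Ginibre and G. Velo construct by compactness, for every $p$ and every $u_0\in\E$, a global weak solution which satisfies the energy inequality; see also \cite[\S9.4]{Caz}. Solutions in $C([0,T];\E)$ are unique when $p<\frac{d+2}{d-2}$ \cite{GV,Kato} and when $p=\frac{d+2}{d-2}$ \cite{CKSTT,TV}. For larger $p$, M. Struwe \cite{Str} obtains weak-strong uniqueness results, which require a sufficiently smooth solution with the same datum. To our knowledge, uniqueness for general finite energy data has remained open for every supercritical pair $(d,p)$. Theorem \ref{thmenergy} settles this question: for $d\geq3$, uniqueness in $C([0,T];\E)$ holds if and only if $p\leq\frac{d+2}{d-2}$. By continuing each $u^\eps$ with \cite{GV}, we also see that global weak solutions with the energy inequality are not unique.

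\medskip
Many instability results are known. N. Burq and M. Zworski \cite{BZ}, R. Carles \cite{Car} and L. Thomann \cite{Th1} show that the semiclassical Gross-Pitaevski flow separates nearby data, following the work of N. Burq, P. G\'erard and N. Tzvetkov on the sphere \cite{BGT}. For \eqref{nls} below the scaling index, M. Christ, J. Colliander and T. Tao \cite{CCT} prove norm inflation, and a loss of derivatives is shown in \cite{AC,Th2}. These results concern sequences of data, and they do not produce two solutions with the same datum. In another direction, F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel \cite{MRRS} prove finite time blow-up for some supercritical pairs $(d,p)$.

\medskip
On the circle, non-uniqueness of very rough solutions of the cubic equation is due to M. Christ \cite{Chr}; see also Q. Peng \cite{Peng}. Our solutions are classical for $t>0$. For the cubic equation on $\R^3$, Theorem \ref{thmgen} covers all $s<\frac12$. This range is sharp, since Y. Luo and J. Zheng \cite{LZ} prove unconditional uniqueness in $\dot H^{1/2}(\R^3)$.

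\medskip
The idea that an unstable self-similar solution leads to non-uniqueness is due to H. Jia and V. \v{S}ver\'ak \cite{JS}. It was carried out with an external force by M. Vishik \cite{Vis} for the Euler equations and by D. Albritton, E. Bru\'e and M. Colombo \cite{ABC} for the Navier-Stokes equations. For the focusing heat equation see \cite{GHLL}. Our task is to find such a solution for a defocusing equation without any force.

Let $b>0$, $\gamma=\alpha+i/b$, and write
$$L=\sqrt{2bt},\qquad y=\frac xL,\qquad \tau=\frac1b\log L,\qquad u=L^{-\gamma}\e^{ib|y|^2/4}v(\tau,y).$$
Then \eqref{nls} becomes a damped Gross-Pitaevski equation with an inverted trap,
$$i\partial_\tau v-H_bv+ibs_cv=f(v),\qquad H_b=-\Delta-1-\frac{b^2}4|y|^2.$$
Its radial stationary solutions satisfy
\begin{equation}\label{eqP}
P''+\frac{d-1}rP'+\Big(1+\frac{b^2r^2}4+ibs_c\Big)P=f(P),\qquad P(0)=a,\quad P'(0)=0.
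\end{equation}
Each of them gives a self-similar solution
\begin{equation}\label{defU}
U(t,x)=L^{-\gamma}\Phi(|x|/L),\qquad \Phi(r)=\e^{ibr^2/4}P(r).
\end{equation}
Define unitary operators by $(\mathcal U(t)v)(x)=L^{-d/2}\e^{-i\tau}\e^{ib|y|^2/4}v(y)$. They conjugate the free flow to the unitary group $\e^{-i\tau H_b}$. Likewise, the propagator of the linearized equation $i\partial_tw+\Delta w=f'(U)w$ is
\begin{equation}\label{defS0}
S_0(t,t')=\mathcal U(t)\,\e^{(\tau-\tau')\LL_b}\,\mathcal U(t')^{-1},\qquad \LL_bv=-iH_bv-if'(P)v.
\end{equation}
An eigenvalue $\lambda$ of $\LL_b$ therefore yields a perturbation of size $t^{\Re\lambda/(2b)}$.

For $b=0$, \eqref{eqP} is the nonlinear Helmholtz equation. Its solutions with $0<a<1$ oscillate and decay slowly (see \cite{MMP}); they are standing waves of infinite mass. When $a$ is close to $1$, such a wave contains a large spherical kink, and flat kinks are transversally unstable \cite{KT,RT}. In Section \ref{secwave} we turn this into a true eigenvalue with the Birman-Schwinger principle. In Section \ref{secprofile} we show that the instability persists for small $b>0$. (For the focusing equation, self-similar profiles close to a standing wave are constructed in \cite{BMR}.)

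Since $b$ is small, the unstable perturbation vanishes at $t=0$ to a very high order. This allows us to lose fixed powers of $t$ in all later estimates. In Section \ref{secapp} we modify $U$ away from the origin to make its mass finite. The exact solutions are built in Sections \ref{seclin} and \ref{secnon}. When $f$ is not smooth we work with functions which never vanish, as T. Cazenave and I. Naumkin do in \cite{CN}.

\begin{rema}
We do not treat the harmonic trap of \cite{BZ,Th1}, which breaks the scale invariance. We also make no claim about the continuation of smooth solutions after blow-up.
\end{rema}

\section{Construction of an unstable standing wave}\label{secwave}

For $0<a<1$, let $Q_a$ be the real solution of \eqref{eqP} with $b=0$. Since $f$ is $C^1$, solutions of \eqref{eqP} exist locally and depend continuously on $(a,b)$.

\begin{lemm}\label{lemQ}
The function $Q_a$ is global, $|Q_a|\leq a$, and $Q_a,Q_a'\to0$ as $r\to\infty$. There are $a_n\to1$ and $r_n\to\infty$ such that $Q_{a_n}(r_n+\cdot)$ converges locally uniformly to a function $q_*$ with $|q_*|<1$ and $q_*(\mp\infty)=\pm1$.
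\end{lemm}

\begin{proof}
Let $G(q)=\frac12q^2-\frac1{p+1}|q|^{p+1}$, which is increasing on $[0,1]$. The function $I=\frac12Q_a'^2+G(Q_a)$ satisfies $I'=-\frac{d-1}rQ_a'^2$. Hence $|Q_a|\leq a$, the solution is global, and $I$ has a limit $I_\infty\geq0$.

Suppose $I_\infty>0$. Every $C^1_{loc}$ limit of translates $Q_a(r+\cdot)$, $r\to\infty$, is then a non-constant solution of
\begin{equation}\label{eq1d}
q''+q=f(q).
\end{equation}
So $\liminf_{r\to\infty}\int_r^{r+1}Q_a'^2>0$, which contradicts $\int_1^\infty Q_a'^2\,\frac{dr}r<\infty$. Thus $I_\infty=0$, and $Q_a,Q_a'\to0$.

For $a>\frac12$, let $r_a$ be the first point where $Q_a=\frac12$. The solution with $a=1$ is constant, so $r_a\to\infty$ as $a\to1$. Along a sequence, $Q_a(r_a+\cdot)$ converges to a solution $q_*$ of \eqref{eq1d} with $|q_*|\leq1$, $q_*(0)=\frac12$ and $q_*\geq\frac12$ on $(-\infty,0]$. A non-constant solution with $|q|\leq1$ is either periodic and sign-changing, or a heteroclinic orbit between $\pm1$. Only the orbit from $1$ to $-1$ is possible here.
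\end{proof}

\begin{prop}\label{propL0}
There exists $a\in(0,1)$ such that the operator $\LL_0$ associated with $P=Q_a$ has an eigenvalue $\lambda_0>0$ on $L^2(\R^d)$.
\end{prop}

\begin{proof}
Set $A=-\Delta-1+|Q_a|^{p-1}$ and $W=(p-1)|Q_a|^{p-1}$. For $v=v_1+iv_2$, the equation $\LL_0v=\lambda v$ reads
\begin{equation}\label{eigen}
Av_2=\lambda v_1,\qquad (A+W)v_1=-\lambda v_2.
\end{equation}
For $\lambda>0$ let $\theta_\lambda(z)=z/(z^2+\lambda^2)$ and
$$B_\lambda=W^{1/2}\theta_\lambda(A)W^{1/2}.$$
This operator is real and self-adjoint. It is compact, because $\theta_\lambda(A)$ maps $L^2$ to $H^2$ and $W$ vanishes at infinity. It is norm continuous in $\lambda$ and tends to $0$ as $\lambda\to\infty$.

If $B_\lambda\phi=-\phi$ with $\phi\neq0$ real, set
$$v_1=-\theta_\lambda(A)W^{1/2}\phi,\qquad v_2=-\lambda(A^2+\lambda^2)^{-1}W^{1/2}\phi.$$
Then $W^{1/2}v_1=\phi$, and \eqref{eigen} holds. By the intermediate value theorem for $\lambda\mapsto\min\sigma(B_\lambda)$, it suffices to find $a$, $\lambda$ and $\phi$ such that
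\begin{equation}\label{test}
\langle B_\lambda\phi,\phi\rangle<-\|\phi\|_{L^2}^2.
\end{equation}

Let $A^*,W^*,B^*_\lambda$ be defined in the same way with $q_*(y_1)$ in place of $Q_a(|y|)$, where $y=(y_1,y')\in\R\times\R^{d-1}$. The operator $A_1=-\partial_1^2-(1-|q_*|^{p-1})$ on $\R$ has a negative potential which vanishes at infinity. So the bottom of its spectrum is a simple isolated eigenvalue $-E<0$, with a normalized eigenfunction $\psi>0$. Let $\delta>0$ be its distance to the rest of the spectrum. Put $h=(W^*)^{1/2}\psi$, so that $\langle h,\psi\rangle>0$.

If $\lambda<\min(E,\delta/2)$ and $\eta\in\R^{d-1}$ satisfies $|\eta|^2=E-\lambda$, then
$$\langle\theta_\lambda(A_1+|\eta|^2)h,h\rangle\leq-\frac{\langle h,\psi\rangle^2}{2\lambda}+\frac2\delta\|h\|_{L^2}^2.$$
Fix $\lambda$ so small that the right-hand side is less than $-2$. Take $\phi=\psi(y_1)\phi_1(y')$, where $\widehat{\phi_1}\neq0$ is supported close to such an $\eta$. By Plancherel's formula in $y'$, \eqref{test} holds for $B_\lambda^*$.

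Finally, $Q_{a_n}(|(r_n+y_1,y')|)\to q_*(y_1)$ boundedly and pointwise. After this translation, $A\to A^*$ in the strong resolvent sense, so $B_\lambda\to B_\lambda^*$ strongly. Hence a translate of $\phi$ satisfies \eqref{test} for $a=a_n$ and $n$ large.
\end{proof}

From now on this $a$ is fixed, and $Q=Q_a$.

\section{Construction of the self-similar profiles}\label{secprofile}

Let $P=P_b$ be the solution of \eqref{eqP}. For $r\to\infty$, we write $h=O_1(r^{-\nu})$ if $|h|+r^{-1}|h'|\lesssim r^{-\nu}$.

\begin{prop}\label{propP}
For small $b>0$, $P_b$ is global, never vanishes, and defines a smooth function on $\R^d$. Moreover $P_b=O_1(r^{-\alpha})$, and $P_b\to Q$ uniformly as $b\to0$.
\end{prop}

\begin{proof}
Set
$$\xi=\Big(1+\frac{b^2r^2}4\Big)^{1/2},\qquad \sigma=\frac{br}{2\xi}\in[0,1),\qquad D=d-1+\sigma^2,$$
so that $\xi'/\xi=\sigma^2/r$ and $b/\xi=2\sigma/r$. Define
$$Z=|P|^2+\xi^{-2}|P'|^2,\qquad Y=Z+\xi^{-2}\Big(\frac Dr\Re(P'\overline P)-\frac2{p+1}|P|^{p+1}\Big).$$
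Put $\delta=|P|^{p-1}+r^{-1}$. For $r\geq1$ we have $Y=(1+O(\delta))Z$, and \eqref{eqP} gives
$$Y'=-\frac DrZ+\frac{2bs_c}{\xi^2}\Im(P\overline{P'})+O\Big(\frac{\delta Z}r\Big),$$
with constants independent of $b$. The middle term is at most $2s_c\sigma Z/r$. Therefore
\begin{equation}\label{lyap}
Y'\leq-\frac1r\Big((1-\sigma)(d-1-\sigma)+2\alpha\sigma-C\delta\Big)Z.
\end{equation}
As $d\geq2$, the function $(1-\sigma)(d-1-\sigma)+2\alpha\sigma$ has a positive minimum on $[0,1]$. A continuity argument gives $R_0,\delta_0,c>0$, independent of $b$, with the following property. If $R\geq R_0$ and $Z(R)\leq\delta_0$, then $P$ is global and
$$Z(r)\leq4Z(R)(R/r)^c\quad\text{for }r\geq R.$$
By Lemma \ref{lemQ} and continuous dependence on $[0,R]$, we can make $Z(R)$ as small as we wish by taking $R$ large and then $b$ small. This proves global existence and uniform convergence.

For fixed $b>0$, both $1-\sigma$ and $\delta$ decay like a power of $r$. So \eqref{lyap} gives $rY'\leq-(2\alpha-Cr^{-c})Y$ for large $r$, and $Y\lesssim r^{-2\alpha}$.

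Finally, multiply \eqref{eqP} by $r^{d-1}\overline P$ and take the imaginary part. This gives
\begin{equation}\label{flux}
r^{d-1}\Im(P'\overline P)=-bs_c\int_0^r|P(r')|^2r'^{\,d-1}\,dr'<0.
\end{equation}
Hence $P$ has no zero, and it is smooth by elliptic regularity.
\end{proof}

\begin{prop}\label{propgrowth}
For small $b>0$, the growth bound $\omega_b=\lim_{\tau\to\infty}\tau^{-1}\log\|\e^{\tau\LL_b}\|_{L^2\to L^2}$ satisfies $\omega_b\geq\lambda_0/2$.
\end{prop}

\begin{proof}
We complexify $\LL_b$ by treating $v$ and $\overline v$ as independent. Then $\LL_b=\mathcal A_b+\mathcal V_b$, where $\mathcal A_b=\mathrm{diag}(-iH_b,iH_b)$ is skew-adjoint and $\mathcal V_b$ is the multiplication by a matrix. By Proposition \ref{propP}, $\mathcal V_b\to\mathcal V_0$ uniformly, and $\mathcal V_0$ vanishes at infinity. For $\Re z>0$,
$$z-\LL_b=(I-\mathcal K_b(z))(z-\mathcal A_b),\qquad \mathcal K_b(z)=\mathcal V_b(z-\mathcal A_b)^{-1}.$$

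We claim that $\mathcal K_b\to\mathcal K_0$ in norm, locally uniformly in $z$. Let $\chi\in C_0^\infty$ be equal to $1$ near $0$, and put $\chi_b(y)=\chi(\sqrt b\,y)$. For $\zeta\notin\R$,
$$\chi_b(H_b-\zeta)^{-1}-(H_0-\zeta)^{-1}\chi_b=(H_0-\zeta)^{-1}\Big([-\Delta,\chi_b]+\frac{b^2|y|^2}4\chi_b\Big)(H_b-\zeta)^{-1}.$$
The middle factor is $O(\sqrt b)$ from $L^2$ to $H^{-1}$, so the right-hand side is $O(\sqrt b)$ on $L^2$. Moreover $\mathcal V_0(1-\chi_b)\to0$ uniformly, and $\mathcal K_0(z)(1-\chi_b)\to0$ in norm because $\mathcal K_0(z)$ is compact. The claim follows.

The operator $I-\mathcal K_0(z)$ is invertible for large $\Re z$. By the analytic Fredholm theorem, it is invertible on the boundary of some disc with centre $\lambda_0$ and radius less than $\lambda_0/2$. Suppose that $\omega_b<\lambda_0/2$ along a sequence $b\to0$. Then $(I-\mathcal K_b)^{-1}$ is holomorphic on the closed disc and uniformly bounded on its boundary. By the maximum principle it is uniformly bounded at $\lambda_0$. Hence $I-\mathcal K_0(\lambda_0)$ is injective, which contradicts Proposition \ref{propL0}.
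\end{proof}

We now determine the initial value of $U$. The function $\Phi$ in \eqref{defU} solves
\begin{equation}\label{eqPhi}
\mathcal D\Phi=f(\Phi),\qquad \mathcal D=\partial_r^2+\Big(\frac{d-1}r-ibr\Big)\partial_r-ib\gamma.
\end{equation}
In the variable $ibr^2/2$, the equation $\mathcal D\phi=0$ is Kummer's equation with parameters $\gamma/2$ and $d/2$. It has solutions
$$\phi_1=r^{-\gamma}\big(1+O(r^{-2})\big),\qquad \phi_2=\e^{ibr^2/2}r^{\gamma-d}\big(1+O(r^{-2})\big),$$
and these expansions can be differentiated \cite[Ch.~7]{Olv}. Their Wronskian has modulus $br^{1-d}$. Note that $\phi_2$ decays faster than $\phi_1$, since $d-\alpha>\alpha$.

If $\mathcal Dh=O(r^{-\nu-2})$, variation of constants gives $(h,h')=k_1(\phi_1,\phi_1')+k_2(\phi_2,\phi_2')$ with $k_1'=O(r^{\alpha-\nu-3})$ and $k_2'=O(r^{d-\alpha-\nu-3})$. Thus, for some $z_1,z_2\in\C$,
\begin{equation}\label{varconst}
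\mathcal Dh=O(r^{-\nu-2})\quad\Longrightarrow\quad h=z_1\phi_1+z_2\phi_2+O_1(r^{-\nu-1}).
\end{equation}
If also $h=O(r^{-\nu})$, then $z_1=0$ when $\nu>\alpha$, and $z_2=0$ when $\nu>d-\alpha$.

\begin{lemm}\label{lemc1}
There are $c_1\neq0$ and $\nu>\alpha$ such that $\Phi=c_1r^{-\gamma}+O_1(r^{-\nu})$. In particular $|\Phi(r)|\sim\langle r\rangle^{-\alpha}$ on $[0,\infty)$.
\end{lemm}

\begin{proof}
By Proposition \ref{propP}, $|f(\Phi)|\lesssim r^{-2}|\Phi|\lesssim r^{-\alpha-2}$. So \eqref{varconst} gives the expansion with some $c_1\in\C$. If $c_1=0$, repeated use of \eqref{varconst} yields $\Phi=O_1(r^{\alpha-d})$. The left-hand side of \eqref{flux} is then $O(r^{-2s_c})$. This is impossible, because the right-hand side is negative and decreasing.
\end{proof}

\section{Construction of the approximate solution}\label{secapp}

Let $b>0$ be small, let $c_1$ be given by Lemma \ref{lemc1}, and let $u_0$ be $(b,c_1)$-admissible. The term $\phi_2$ is a wave with phase $|x|^2/4t$ which leaves the origin. We have to follow it, together with its harmonics, through the region where $u_0$ differs from $c_1|x|^{-\gamma}$.

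Set $\mu=\frac d2-\gamma=s_c-i/b$. For $\iota=(j,k,l)\in\N^3$ define
$$\rho_\iota=j+k\mu+l\overline\mu,\qquad \nu_\iota=\Re\rho_\iota,\qquad n=k-l,\qquad e_\iota=t^{\rho_\iota}\e^{in|x|^2/4t}.$$
Then $e_\iota e_{\iota'}=e_{\iota+\iota'}$ and $\overline{e_{jkl}}=e_{jlk}$. We call $\nu_\iota$ the order of $e_\iota$.

We look for a formal solution $\sum g_\iota(x)e_\iota$ with $g_{000}=u_0$. Taylor's formula at $u_0$ gives
$$f\Big(\sum g_\iota e_\iota\Big)=\sum F_\iota e_\iota.$$
Each $F_{jkl}$ is a finite sum of products of a derivative of $f$ of order $q$ at $u_0$ with $q$ coefficients or their conjugates. The orders of these coefficients add up to $\nu_{jkl}$, and their first indices are at most $j$. By identifying the coefficients we obtain, for $j\geq-2$,
\begin{equation}\label{cascade}
\frac{n(1-n)|x|^2}4\,g_{j+2,k,l}+i\Big(\rho_{j+1,k,l}+\frac{nd}2+n\,x\cdot\nabla\Big)g_{j+1,k,l}+\Delta g_{jkl}=F_{jkl}.
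\end{equation}
Here $g$ and $F$ are zero when the first index is negative. Given $c_2\in\C$, we take
\begin{equation}\label{start}
g_{000}=u_0,\qquad g_{010}=c_2|x|^{\gamma-d},\qquad g_{0kl}=0\text{ otherwise}.
\end{equation}
Let $\kappa=(d-\alpha-\beta)/s_c\in(0,1)$. We write $g\in S^{-\theta}$ if $|\partial^\ell g|\lesssim|x|^{-\theta-|\ell|}$ for $|x|\geq r_0/2$ and all $\ell$.

\begin{lemm}\label{lemformal}
The system \eqref{cascade}, \eqref{start} has a solution $g_\iota\in C^\infty(\R^d\setminus\{0\})$ such that
$$g_\iota\in S^{-\beta-\kappa\nu_\iota},\qquad g_\iota=c_\iota|x|^{-\gamma-2\rho_\iota}\quad\text{for }|x|\leq r_0.$$
The constants $c_\iota$ depend only on $b,c_1,c_2$. Those with $k=l=0$ do not depend on $c_2$, and the others vanish when $c_2=0$.
\end{lemm}

\begin{proof}
The functions \eqref{start} have these properties. They satisfy \eqref{cascade} for $j=-2$, and also for $j=-1$ when $n\in\{0,1\}$.

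Assume that the coefficients with first index less than $J\geq1$ are known. Since $\beta(p-1)>2$, we have $F_\iota\in S^{-\beta-\kappa\nu_\iota-2}$ for $j<J$. The identity $f(u_0(1+z))=f(u_0)f(1+z)$ shows that these $F_\iota$ are multiples of $|x|^{-\gamma-2\rho_\iota-2}$ for $|x|\leq r_0$. Now let $\iota=(J,k,l)$.

If $n\notin\{0,1\}$, we obtain $g_\iota$ from \eqref{cascade} with $j=J-2$, by dividing by $n(1-n)|x|^2/4$. If $n=0$, we use \eqref{cascade} with $j=J-1$ and divide by $i\rho_\iota\neq0$. In both cases $g_\iota$ has the required properties.

If $n=1$, then \eqref{cascade} with $j=J-1$ reads
$$\Big(x\cdot\nabla+\rho_\iota+\frac d2\Big)g_\iota=\tilde F,$$
where $\tilde F\in S^{-\beta-\kappa\nu_\iota}$ is a multiple of $|x|^{-\gamma-2\rho_\iota}$ for $|x|\leq r_0$. There we take $g_\iota=\tilde F/(\mu-\rho_\iota)$, which is possible because $\nu_\iota\geq s_c+1$. We continue $g_\iota$ along the rays by
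$$g_\iota(r\vartheta)=r^{-\rho_\iota-\frac d2}\Big(r_0^{\rho_\iota+\frac d2}g_\iota(r_0\vartheta)+\int_{r_0}^rr'^{\,\rho_\iota+\frac d2-1}\tilde F(r'\vartheta)\,dr'\Big),\qquad|\vartheta|=1.$$
Since $\nu_\iota+\frac d2-(\beta+\kappa\nu_\iota)=(1-\kappa)(\nu_\iota-s_c)>0$, we get $g_\iota\in S^{-\beta-\kappa\nu_\iota}$.

The assertions on the constants follow from the same induction.
\end{proof}

Let $N\geq d+2$ and $U^N=\sum_{\nu_\iota\leq N}g_\iota e_\iota$. By \eqref{cascade}, all terms of order at most $N-2$ cancel in $R^N=(i\partial_t+\Delta)U^N-f(U^N)$. Taylor's formula with a remainder of high order gives, for $|x|\geq r_0/2$ and small $t$,
\begin{equation}\label{resext}
|\partial_x^\ell R^N|\lesssim\big(t|x|^{-\kappa}\big)^{N-2}\big(|x|/t\big)^{|\ell|}.
\end{equation}
For $|x|\leq r_0$ we have $U^N=L^{-\gamma}\Psi_{c_2}(|x|/L)$, where
$$\Psi_{c_2}(r)=\sum_{\nu_\iota\leq N}c_\iota(2b)^{-\rho_\iota}r^{-\gamma-2\rho_\iota}\e^{inbr^2/2}.$$
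In this region the small parameter is $t/|x|^2\sim r^{-2}$. The same cancellation gives, for large $r$,
\begin{equation}\label{resPsi}
\partial_r^j\big(\mathcal D\Psi_{c_2}-f(\Psi_{c_2})\big)=O(r^{j-\alpha-2-2(N-2)})=O(r^{j-N-2}).
\end{equation}

\begin{lemm}\label{lemmatch}
There exists $c_2\in\C$ such that $\partial_r^j(\Phi-\Psi_{c_2})=O(r^{j-N})$ for all $j\geq0$.
\end{lemm}

\begin{proof}
For any $c_2$, the function $h=\Phi-\Psi_{c_2}$ satisfies $|\mathcal Dh|\lesssim r^{-2}|h|+r^{-N-2}$.

First take $c_2=0$. By Lemma \ref{lemc1}, $h=O_1(r^{-\nu})$ with $\nu>\alpha$. Repeated use of \eqref{varconst} gives $h=O_1(r^{\alpha-d})$, and then
$$\Phi-\Psi_0=z_2\phi_2+O_1(r^{\alpha-d-1}).$$
By \eqref{start} and Lemma \ref{lemformal},
$$\Psi_{c_2}-\Psi_0=c_2(2b)^{-\mu}\phi_2+O_1(r^{\alpha-d-1}).$$
Now choose $c_2=(2b)^\mu z_2$. Then $h=O_1(r^{\alpha-d-1})$, and repeated use of \eqref{varconst} gives $h=O_1(r^{-N})$.

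Since $|\Phi|\sim r^{-\alpha}$, differentiating \eqref{eqPhi} shows by induction that $\partial_r^j\Phi=O(r^{j-\alpha})$. The same bounds hold for $\Psi_{c_2}$. The estimates for $j\geq2$ follow by differentiating the equation of $h$ and using \eqref{resPsi}.
\end{proof}

Define $X=\sqrt t+|x|$ and $\varrho=X^{-\alpha}\jx^{\alpha-\beta}$.

\begin{prop}\label{propapp}
Let $m,M\in\N$. There exist $T_0\in(0,1]$ and a smooth function $\ua$ on $(0,T_0]\times\R^d$, equal to $U$ for $|x|\leq r_0/2$, such that:\\
$(i)$ $|\partial_t^j\partial_x^\ell\ua|\lesssim\varrho\,(\jx/t)^{2j+|\ell|}$ for $j\leq1$ and all $\ell$, and $|\ua|\gtrsim\varrho$ if $p$ is not an odd integer;\\
$(ii)$ the error $R=(i\partial_t+\Delta)\ua-f(\ua)$ satisfies $\|R(t)\|_m\lesssim t^M$;\\
$(iii)$ if we set $\ua(0)=u_0$, then $\ua\in C([0,T_0];H^s)$ for all $s<s_c$, and $\ua\in C([0,T_0];\E)$ if $s_c>1$.
\end{prop}

\begin{proof}
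Take $\chi\in C_0^\infty(\{|x|<r_0\})$ with $0\leq\chi\leq1$ and $\chi=1$ for $|x|\leq r_0/2$. With $N$ large and $c_2$ given by Lemma \ref{lemmatch}, set
$$\ua=\chi U+(1-\chi)U^N.$$
Assertion $(i)$ holds for $U$ on $|x|\leq r_0$, by the bounds on $\Phi$ and the equation. For $|x|\geq r_0/2$ it follows from Lemma \ref{lemformal}; there $\ua=u_0+O(t^c|x|^{-\beta})$, which gives the lower bound.

For $|x|\leq r_0/2$ we have $R=0$. For $|x|\geq r_0$ we use \eqref{resext}. In the remaining annulus,
$$R=(1-\chi)R^N+[\Delta,\chi](U-U^N)+\chi f(U)+(1-\chi)f(U^N)-f(\ua),$$
and Lemma \ref{lemmatch} gives $|\partial_x^\ell(U-U^N)|\lesssim t^{(N-\alpha)/2-|\ell|}$. So $(ii)$ holds when $N$ is large.

We prove $(iii)$. As $t\to0$, $\ua\to u_0$ at each $x\neq0$. Moreover $|\ua|\lesssim|x|^{-\alpha}\jx^{\alpha-\beta}$. This function is in $L^2$. It is also in $L^{p+1}$ when $\alpha(p+1)<d$, which means $s_c>1$. Dominated convergence gives continuity in these spaces. By interpolation, it remains to bound $\ua(t)$ in $H^s$, uniformly in $t$, for $0\leq s<s_c$.

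In the expansions of $\Phi$ and $U^N$, separate the terms with $k=l=0$ from the others, and cut them off in the region $|x|\leq L$. This gives $\ua=U_1+U_2$ with
$$|\partial_x^\ell U_1|\lesssim\varrho X^{-|\ell|},\qquad |\partial_x^\ell U_2|\lesssim t^{s_c}X^{\alpha-d}(X/t)^{|\ell|}.$$
Use a smooth partition of unity into the regions $X\sim\Lambda$, where $\Lambda\geq\sqrt t$ is dyadic. The corresponding piece of $U_1$ has $H^s$ norm $O(\Lambda^{s_c-s})$ if $\Lambda\leq1$, and $O(\Lambda^{d/2-\beta})$ if $\Lambda\geq1$. The piece of $U_2$ has $H^s$ norm $O((t/\Lambda)^{s_c-s})$. The sums over $\Lambda$ are bounded uniformly in $t$.
\end{proof}

\section{Linear instability}\label{seclin}

We fix the parameters in the following order. Set
$$m=4d,\qquad K=(m+1)^2.$$
By Proposition \ref{propgrowth}, we can choose $b$ so small that
\begin{equation}\label{omega}
\omega:=\frac{\omega_b}{2b}>6K.
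\end{equation}
This determines $c_1$. Let $u_0$ be any $(b,c_1)$-admissible datum, and take $\ua$ from Proposition \ref{propapp} with $M\geq2\omega$.

By Proposition \ref{propapp}$(i)$, there is $c>0$ such that, whether or not $p$ is an odd integer,
\begin{equation}\label{Dqf}
|D^qf(\ua+z)|\lesssim\varrho^{p-q}\qquad\text{for }|z|\leq c\varrho,\quad q\geq0.
\end{equation}
Write $f'(\ua)w=V_1w+V_2\overline w$, where $V_1$ is real. Since $\varrho^{p-1}\leq t^{-1}\jx^{-2}$, we have
\begin{equation}\label{estV}
|\partial_x^\ell V_i|\lesssim t^{-1-|\ell|}\jx^{|\ell|-2},\qquad |\partial_tV_i|\lesssim t^{-3}.
\end{equation}
In particular, multiplication by $V_i(t)$ is bounded on each $\Sigma^k$ for $t>0$. So the equation
\begin{equation}\label{lin}
i\partial_tw+\Delta w=f'(\ua)w
\end{equation}
has a real-linear propagator $S(t,t')$ on these spaces, for $t,t'\in(0,T_0]$.

The next lemma controls the derivatives by the $L^2$ norm. The exponent $K$ in it does not depend on $b$.

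\begin{lemm}\label{lemreg}
For $0<t'\leq t\leq T_0$, the solutions of \eqref{lin} satisfy
$$\|w(t)\|_m\lesssim t'^{-K}\|w(t')\|_m+\sup_{t'\leq t''\leq t}t''^{-K}\|w(t'')\|_{L^2}.$$
\end{lemm}

\begin{proof}
By density we may assume that $w(t')$ is a Schwartz function. Let $1\leq k\leq m$, and let $\Gamma$ be one of the operators which define $\|\cdot\|_k$. We have $\|[\Delta,\Gamma]w\|_{L^2}\lesssim\|w\|_k$.

By \eqref{estV}, the $L^2$ norm of $\Gamma(f'(\ua)w)$ is $O(t^{-k-1}\|w\|_{k-1})$, unless $\Gamma$ is a pure derivative of order $k$. In that case the same bound holds after subtracting $V_1\Gamma w+V_2\overline{\Gamma w}$. As $V_1$ is real, we get
$$\frac d{dt}\|w\|_k^2=2\sum_z\Im\int V_2\,\nabla\overline z\cdot\nabla\overline z+O(\mathcal R),\qquad \mathcal R=\|w\|_k^2+t^{-2k-2}\|w\|_{k-1}^2,$$
where $z$ runs over the functions $\partial_{i_1}\cdots\partial_{i_{k-1}}w$.

We remove the sum by modifying the energy. We have $\partial_tz=i\Delta z+O(t^{-k}\|w\|_{k-1})$ in $L^2$. An integration by parts and \eqref{estV} give
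$$\frac d{dt}\Re\int V_2\overline z^{\,2}=-2\Im\int V_2\,\nabla\overline z\cdot\nabla\overline z+O(\mathcal R).$$
Add the two identities and note that $|\int V_2\overline z^{\,2}|\lesssim t^{-1}\|w\|_{k-1}^2$. Gronwall's inequality yields
$$\|w(t)\|_k\lesssim\|w(t')\|_k+\sup_{t'\leq t''\leq t}t''^{-k-1}\|w(t'')\|_{k-1}.$$
We conclude by induction, since $\sum_{k=1}^m(k+1)\leq K$.
\end{proof}

\begin{prop}\label{proplin}
There exists $T_1\in(0,T_0]$ such that
\begin{equation}\label{estS}
\|S(t,t')\|_{\Sigma^m\to\Sigma^m}\lesssim t'^{-K}(t/t')^{\omega+1},\qquad0<t'\leq t\leq T_1.
\end{equation}
Moreover \eqref{lin} has a solution $w_*\in C((0,T_1];\Sigma^m)$ with $0<\|w_*(t)\|_m\leq t^{\omega-2K}$ for all $t\in(0,T_1]$.
\end{prop}

\begin{proof}
We first study $S_0$. For $0<t'<t$,
$$S_0(t,t')\phi-\e^{i(t-t')\Delta}\phi=\int_{t'}^tS_0(t,t'')\Big[-if'(U(t''))\,\e^{i(t''-t')\Delta}\phi\Big]dt''.$$
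The free flow maps $L^2$ to $L^2_{loc}(\R;H^{1/2}_{loc})$, by the local smoothing estimate \cite{CS}. By the Aubin-Lions lemma it is compact from $L^2$ to $L^2_{loc}(\R^{1+d})$. Since $|f'(U)|\lesssim X^{-2}$, the right-hand side is a compact operator on $L^2$.

By \eqref{defS0}, $\mathcal M=\e^{\LL_b}$ is thus the sum of a unitary operator and a compact one. Its spectral radius is $\e^{\omega_b}>1$. So its spectrum of maximal modulus consists of finitely many isolated eigenvalues, with a real spectral projector $\Pi$ of finite rank. As $\mathcal S(\R^d)$ is dense, $\Pi$ maps a finite dimensional subspace of $\mathcal S(\R^d)$ onto its range. Jordan's normal form then gives $J\in\N$ and a bounded sequence $(\phi_n)$ in $\mathcal S(\R^d)$ such that, for large $n$,
\begin{equation}\label{jordan}
\|\mathcal M^n\|\sim\|\mathcal M^n\phi_n\|_{L^2}\sim n^J\e^{n\omega_b}.
\end{equation}
Set $\Theta(r)=r^\omega(1+\log r)^J$ for $r\geq1$. We deduce $\|S_0(t,t')\|_{L^2\to L^2}\lesssim\Theta(t/t')$.

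Next we compare $S$ with $S_0$. The difference $f'(\ua)-f'(U)$ vanishes for $|x|\leq r_0/2$, so it is bounded uniformly in $(t,x)$. Moreover
$$\int_{t'}^t\Theta(t/t'')\Theta(t''/t')\,dt''\leq\Theta(t/t')\int_0^t\big(1+\log(t/t'')\big)^Jdt''\lesssim t\,\Theta(t/t').$$
Duhamel's formula therefore gives, for small $t$,
\begin{equation}\label{compare}
\|S(t,t')\|_{L^2\to L^2}\lesssim\Theta(t/t'),\qquad\|S(t,t')-S_0(t,t')\|_{L^2\to L^2}\lesssim t\,\Theta(t/t').
\end{equation}
Together with Lemma \ref{lemreg}, this proves \eqref{estS}.

Finally, set $t_n=T_1\e^{-2bn}$ and
$$w_n(t)=\Theta(T_1/t_n)^{-1}S(t,t_n)\,\mathcal U(t_n)\phi_n.$$
By \eqref{jordan} and \eqref{compare}, we can fix $T_1$ so small that $\|w_n(T_1)\|_{L^2}\gtrsim1$. We also have $\|w_n(t)\|_{L^2}\lesssim t^\omega$ on $[t_n,T_1]$, and $\|w_n(t_n)\|_m\lesssim t_n^{\omega-m/2}$. By Lemma \ref{lemreg},
$$\|w_n(t)\|_m\lesssim t^{\omega-2K},\qquad t_n\leq t\leq T_1.$$
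The embedding $\Sigma^m\subset L^2$ is compact, so a subsequence of $w_n(T_1)$ converges in $L^2$ to a nonzero element of $\Sigma^m$. The solution with this value at $T_1$ is nonzero at every time, and it satisfies the last bound on $(0,T_1]$. We take for $w_*$ a small multiple of it.
\end{proof}

\section{Non-uniqueness}\label{secnon}

The function $u=\ua+w$ solves the equation in \eqref{nls} if
\begin{equation}\label{eqw}
i\partial_tw+\Delta w=f'(\ua)w+\mathcal N(w)-R,
\end{equation}
where $\mathcal N(w)=f(\ua+w)-f(\ua)-f'(\ua)w$.

\begin{lemm}\label{lemN}
There exists $c>0$ such that, for $0<t\leq T_0$ and $\|w\|_m,\|w'\|_m\leq c$,
$$\|\mathcal N(w)-\mathcal N(w')\|_m\lesssim t^{-K}\big(\|w\|_m+\|w'\|_m\big)\|w-w'\|_m.$$
\end{lemm}

\begin{proof}
We have $\varrho\gtrsim\jx^{-d}$ and $m=4d$. So Sobolev's inequality gives
\begin{equation}\label{sobolev}
|\partial^\ell w|\lesssim\varrho\,\|w\|_m\qquad\text{for }|\ell|\leq m/2.
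\end{equation}
In particular \eqref{Dqf} applies to the integrand in
$$\mathcal N(w)-\mathcal N(w')=\int_0^1\!\!\int_0^1D^2f(\ua+\theta w_\sigma)[w_\sigma,w-w']\,d\theta\,d\sigma,\qquad w_\sigma=w'+\sigma(w-w').$$
Apply an operator $\Gamma$ of order at most $m$ and expand the derivatives. By \eqref{Dqf} and Proposition \ref{propapp}$(i)$, each term is bounded by
$$Ct^{-m}\jx^k\varrho^{p-q}\prod_{i=1}^q|\partial^{\ell_i}w_i|,\qquad q\geq2,\quad k+\sum_i|\ell_i|\leq m.$$
Here one $w_i$ is $w-w'$ and the others are $w_\sigma$. We estimate the factor with the most derivatives, multiplied by $\jx^k$, in $L^2$. For the other factors we use \eqref{sobolev}. What remains is $t^{-m}\varrho^{p-1}\leq t^{-K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgen}]
Let $T\leq T_1$ and $\eps\in[-1,1]$. We look for $w=\eps w_*+z$ with
\begin{equation}\label{fixed}
z(t)=\int_0^tS(t,t')\Big[-i\big(\mathcal N(\eps w_*+z)-R\big)(t')\Big]dt'.
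\end{equation}
We work in the unit ball of the Banach space of functions $z\in C((0,T];\Sigma^m)$ with finite norm $\sup_tt^{2K-\omega}\|z(t)\|_m$.

On this ball, Lemma \ref{lemN} and Proposition \ref{propapp}$(ii)$ give
$$\|(\mathcal N(\eps w_*+z)-R)(t')\|_m\lesssim t'^{\,2\omega-5K}.$$
By \eqref{estS} and \eqref{omega}, the $\Sigma^m$ norm of the right-hand side of \eqref{fixed} is at most
$$Ct^{\omega+1}\int_0^tt'^{\,\omega-6K-1}dt'\lesssim t^{\omega+1}.$$
The same computation shows that its Lipschitz constant in $z$ is $O(T)$. So, for $T$ small and independent of $\eps$, equation \eqref{fixed} has a solution $z^\eps$. Then $\eps w_*+z^\eps$ solves \eqref{eqw}. We set
$$u^\eps=\ua+\eps w_*+z^\eps.$$

The difference $u^\eps-\ua$ is continuous in $\Sigma^m$ and tends to $0$ as $t\to0$. Thus $u^\eps(0)=u_0$, and $u^\eps$ has the continuity properties of Proposition \ref{propapp}$(iii)$. By Sobolev's inequality it is a classical solution for $t>0$, and $|u^\eps|\lesssim\varrho\leq t^{-\alpha/2}$. For small $\delta>0$,
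$$|f(u^\eps)|\lesssim t^{\delta-1}|x|^{-\alpha-2\delta}\jx^{\alpha-\beta}\in L^1([0,T];L^2).$$
We may therefore let the initial time tend to $0$ in Duhamel's formula. So $u^\eps$ is a regular solution.

Let $t_0>0$. On $[t_0,T]$, all the $u^\eps$ solve the equation in which $f$ is replaced by the globally Lipschitz function $\min(|u|,\Lambda)^{p-1}u$, for some large $\Lambda$. For this equation, solutions which are continuous in $L^2$ are unique in both time directions and conserve mass. If they lie in $H^1$, they also conserve energy \cite[Theorem~3.3.1]{Caz}. Letting $t_0\to0$, we obtain $(i)$ and $(ii)$.

Suppose that $u^\eps(t)$ and $u^{\eps'}(t)$ are proportional at some time $t>0$. They have the same mass, so $u^{\eps'}(t)=\e^{i\theta}u^\eps(t)$ with $\theta\in\R$. By the uniqueness just quoted, this relation holds on $(0,T]$. Letting $t\to0$ gives $\e^{i\theta}=1$. Then \eqref{fixed} gives $z^\eps=z^{\eps'}$, so $(\eps-\eps')w_*=0$ and $\eps=\eps'$. This proves $(iii)$.
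\end{proof}

\begin{proof}[Proof of Theorem \ref{thmenergy}]
By Theorem \ref{thmgen}, we only have to find enough admissible data. Let $\eta>0$ be smooth, equal to $1$ near $0$ and to $|x|^{\alpha-\beta}$ for large $|x|$. For $\lambda\geq1$, the function $c_1|x|^{-\gamma}\eta(\lambda x)$ is admissible. Its norm in $\E$ is
$$O\big(\lambda^{1-s_c}+\lambda^{\alpha-d/(p+1)}\big),$$
which tends to $0$ as $\lambda\to\infty$ because $s_c>1$.

If $p$ is an odd integer, we may instead take $\eta\in C_0^\infty$ equal to $1$ near $0$. Then $\phi+c_1|x|^{-\gamma}\eta(\lambda x)$ is admissible for every $\phi\in C_0^\infty(\R^d\setminus\{0\})$, and it tends to $\phi$ in $\E$. Since $d\geq3$, these functions $\phi$ are dense in $\E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
Take the solutions $u^0$ and $u^1$ of Theorem \ref{thmgen}. Set $T'=T/2$ and, for $0<h<T'$,
$$v_h^1(t)=u^0(t+h),\qquad v_h^2(t)=u^1(t+h).$$
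These are bounded classical solutions. As $h\to0$ they converge in $C([0,T'];X)$ to $u^0$ and $u^1$. The conclusion follows from Theorem \ref{thmgen}$(iii)$.
\end{proof}

\end{document}
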